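\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\sE}{\mathsf E}
\newcommand{\sH}{\mathsf H}
\newcommand{\sF}{\mathsf F}
\newcommand{\sM}{\mathsf M}
\newcommand{\bw}{\mathbf w}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title[Weyl bounds in the level and hybrid aspects]{Weyl bounds for triple product $L$-functions\\ in the level and hybrid aspects}
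\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix two cuspidal representations $\pi_1,\pi_2$ of level one. Blomer, Jana and Nelson proved the Weyl bound for $L(1/2,\pi_1\otimes\pi_2\otimes\pi_3)$ when $\pi_3$ has level one and large spectral parameter $T$. We let the level $q$ of $\pi_3$ grow, and obtain the Weyl bound in terms of the full conductor if $q\le T^{50/71}$, if $q$ is a cube, or if $q\le T^4$ is a square. For every square $q$ we reach at least the Burgess exponent. The same argument gives $L(1/2+it,\pi_1\otimes\pi_2\otimes\chi)\ll (mT)^\eps(m^{3/4}T^{1/2}+(mT)^{2/3})$, with $T=1+|t|$, for all primitive characters $\chi$ modulo $m$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Weyl bound and the level}
The convexity bound for a central $L$-value is the analytic conductor to the power $1/4+\eps$. The traditional goals below it are the Burgess exponent $3/16$ and the Weyl exponent $1/6$. This paper concerns these exponents for the triple product $L$-function, which has degree $8$.

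All representations have trivial central character. If $\pi$ has arithmetic conductor $q$ and Casimir eigenvalue $-1/4-t_\pi^2$, put $T_\pi=1+|t_\pi|$ and $C(\pi)=qT_\pi^2$. Except in Theorem~\ref{thm4}, $\pi_1$ and $\pi_2$ are fixed cuspidal representations of level one, holomorphic or Maa{\ss}, and implied constants may depend on them and on $\eps$. The conductor of $\pi_1\otimes\pi_2\otimes\pi_3$ is then $\asymp C(\pi_3)^4$. Improving on Bernstein and Reznikov \cite{BR}, Blomer, Jana and Nelson \cite{BJN} showed that
\begin{equation}\label{BJN}
\sum_{T\le T_{\pi_3}\le T+T^{1/3}}L(1/2,\pi_1\otimes\pi_2\otimes\pi_3)\ll T^{4/3+\eps},
\end{equation}
where $\pi_3$ runs over cuspidal representations of level one. The terms are nonnegative, so each satisfies the Weyl bound. For holomorphic $\pi_1,\pi_2$ of equal weight, \eqref{BJN} was extended to any fixed level in \cite{Ad}.

For growing level there are the subconvex bounds of \cite{Ve,Hu,HMN,Mi}, and those of \cite{MV,HY} for Rankin--Selberg $L$-functions. To our knowledge they do not reach the Weyl exponent. We show that this exponent persists in several wide ranges of the level, some of which allow $T$ to stay bounded.

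\begin{theorem}\label{thm1}
Let $\pi_3$ be cuspidal of conductor $q$, and put $T=T_{\pi_3}$. Then
\begin{equation}\label{weyl}
L(1/2,\pi_1\otimes\pi_2\otimes\pi_3)\ll (qT^2)^{2/3+\eps}
\end{equation}
in each of the following cases:
\begin{enumerate}
\item[(a)] $q$ is any integer with $q\le T^{50/71}$;
\item[(b)] $q$ is a cube;
\item[(c)] $q$ is a square and $q\le T^4$.
\end{enumerate}
If $q=m^2$, where $m$ is squarefree and has no prime factor larger than $y$, then \eqref{weyl} holds with an additional factor $y^{1/3}$. For every square $q$,
\begin{equation}\label{burgess}
L(1/2,\pi_1\otimes\pi_2\otimes\pi_3)\ll (qT)^\eps\big(q^{3/4}T+(qT^2)^{2/3}\big).
\end{equation}
\end{theorem}

These bounds come from a single moment estimate. Choose a factorization
\begin{equation}\label{fact}
q=r^2s^3d,\qquad r\text{ squarefree},\qquad (r,sd)=1.
\end{equation}
For $p^k\,\|\,rs$ with $k\ge1$, let $J_p\subseteq\PGL_2(\Q_p)$ be the image of the group of matrices in $\sm{\Z_p}{p^{-k}\Z_p}{qp^{-k}\Z_p}{\Z_p}$ with unit determinant, and fix an irreducible representation $\tau_p$ of $J_p$. For $1\le H\le T$, let $\mathcal F$ be the set of cuspidal $\pi$ of conductor $q$ with $T\le T_\pi\le T+H$ whose newvector generates $\tau_p$ for each $p\mid rs$.

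\begin{theorem}\label{thm2}
Put $C=qT^2$ and $K=rsT/H$. Suppose that
\begin{enumerate}
\item[(i)] every prime that divides $d$ to an odd power also divides $s$, or
\item[(ii)] $r=1$ and $H\ge T^{7/71}$.
\end{enumerate}
Then
\begin{equation}\label{moment}
\sum_{\pi\in\mathcal F}L(1/2,\pi_1\otimes\pi_2\otimes\pi)\ll C^\eps\Big(\frac CK+\sqrt{CK}\Big).
\end{equation}
\end{theorem}

The case $q=1$, $H=T^{1/3}$ is \eqref{BJN}. In general $C/K$ is the expected size of $\mathcal F$, and $K=C^{1/3}$ gives the Weyl bound. The continuous spectrum yields the following companion result.

\begin{theorem}\label{thm3}
Let $\chi$ be a primitive Dirichlet character modulo $m$, let $t\in\R$, and put $T=1+|t|$. Then
\[
L(1/2+it,\pi_1\otimes\pi_2\otimes\chi)\ll (mT)^\eps\big(m^{3/4}T^{1/2}+(mT)^{2/3}\big).
\]
The first term may be omitted if $m$ is a cube. If $m$ is squarefree and has no prime factor larger than $y$, the left side is $\ll y^{1/6}(mT)^{2/3+\eps}$.
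\end{theorem}

The Weyl bound is also uniform in the levels of the first two factors.

\begin{theorem}\label{thm4}
Let $\pi_1,\pi_2$ be cuspidal with coprime squarefree conductors $N_1,N_2$ and with $T_{\pi_1},T_{\pi_2}\le B$. Suppose that $N=N_1N_2\le T^{19/26}$. With $\pi_3$ running over cuspidal representations of level one,
\[
\sum_{T\le T_{\pi_3}\le T+N^{2/3}T^{1/3}}L(1/2,\pi_1\otimes\pi_2\otimes\pi_3)\ll_{B,\eps}(NT^2)^{2/3+\eps}.
\]
\end{theorem}

\subsection{Remarks}
1) One would like \eqref{weyl} for every $q$, and we do not prove this. For bounded $T$ and a prime $p$, we get the Weyl exponent at level $p^3$, the Burgess exponent at level $p^2$, and no saving at level $p$. Nor do we lower the exponent $4/3$ in \eqref{BJN}.

2) The exponents in the bounds do not involve the approximation $\theta=7/64$ to the Ramanujan conjecture \cite{KS}. Only the ranges do. Under Selberg's eigenvalue conjecture, Theorem~\ref{thm1}(a) holds for $q\le T$ and Theorem~\ref{thm4} for $N\le T$.

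3) Taking $r=1$, $s$ maximal and $H=T^{1/3}$ gives \eqref{weyl} for all $q$ with an additional factor $\prod_{p\mid q}p^{2/3}$.

\subsection{Comparison with earlier work}
The shape of \eqref{moment} is familiar from spectral reciprocity formulae such as \cite{BK}. Trading a factor of the modulus against the archimedean conductor goes back to Heath-Brown \cite{HB}. In degrees $1$ and $2$, Weyl bounds in the level aspect come from cubic moments \cite{PY,HPY}. The closest work in that aspect is by Yang \cite{Ya1}, who proves the Weyl bound on $\mathrm{GL}_2$ for simple supercuspidal ramification. A Rankin--Selberg version is outlined in \cite[Remark~1.11]{Ya1}, and a moment estimate for it is supplied in \cite{Ya2}.

We start, as in \cite{BR,Ve,MV}, from Bessel's inequality for a product of two automorphic forms, and then regroup the four factors. The Kuznetsov formula, which is central to \cite{BJN}, is not used. Test vectors that are not pure tensors were proposed in \cite[\S1.3]{BJN} and employed for holomorphic forms in \cite{Ad}. The use of an integral kernel for the trilinear form in Kirillov models is close to \cite{BJN2}. We normalize the kernel with microlocalized vectors in the manner of \cite{NV}, and treat it by differencing, as one does for trilinear oscillatory integrals \cite{CLTT}.

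\subsection{Box norms}
Write $\phi^u$ for the translate of $\phi$ by an adelic unipotent matrix. Local operator norm estimates bound the moment in terms of the averages
\[
\E_{|u|\le U}\,\E_{|x|\le V}\int\phi^{u+x}\,\overline{\phi^u}\,\overline{\phi^x}\,\phi
\]
for fixed $\phi\in\pi_1$ or $\pi_2$. These are box norms along horocycles, and their expected size is $1/U+1/V$. For $U=V$ we prove this upper bound with the Carleson--Sj\"olin inequality and a $p$-adic analogue. In the application $U$ is at most $K$, and typically $V$ is much smaller than $U$. Applying the spectral gap to the $x$-average would cost a power of $V$ depending on $\theta$. The expression is symmetric, however, so we may apply it to the longer $u$-average, where there is room for the loss.

\subsection{Plan for the paper}
Section~\ref{s2} collects the results that we quote. Sections~\ref{s3} and~\ref{s4} treat the real place and the finite places. Section~\ref{s5} estimates the box norms, and the theorems are deduced in \S\ref{s6}.

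\section{Preliminaries}\label{s2}

\subsection{Basic notation}
Let $G=\PGL_2$, and give $[G]=G(\Q)\backslash G(\mathbb A)$ its invariant probability measure. The group acts on functions by right translation. Put
\[
n(x)=\sm1x01,\qquad n'(x)=\sm10x1,\qquad a(y)=\sm y001,\qquad w_0=\sm0{-1}10,\qquad \phi^u=n(u)\phi.
\]
Let $\psi$ be the standard character of $\mathbb A/\Q$, so that $\psi_\infty(x)=e(x)=e^{2\pi ix}$. The symbol $\E$ denotes an average. We write $A\preccurlyeq B$ for $A\ll C^\eps B$, and $Z=C^\eps$. A quantity is \emph{negligible} if it is $O_A(C^{-A})$ for every $A$.

Generic unitary local representations are realized in their Kirillov models, inside $L^2(d^\times y)$. At the real place, the Lie algebra elements $\sE=\sm0100$, $\sH=\frac12\sm100{-1}$, $\sF=\sm0010$ and the Casimir element $\Omega=\sH^2-\sH+\sE\sF$ satisfy
\begin{equation}\label{kir}
\sE=2\pi iy,\qquad \sH=y\partial_y,\qquad \sF=(2\pi iy)^{-1}(\Omega-y^2\partial_y^2).
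\end{equation}
For $W\in\pi_{i,\infty}$, $i=1,2$, let $\phi_W\in\pi_i$ be the form whose Whittaker function is $W$ at infinity and is normalized spherical at the primes. We call it \emph{standard} if $W$ is a fixed element of $C_c^\infty(\R^\times)$. Standard forms are bounded, and they are preserved by $\sE^{\pm1},\sH,\sF$.

\subsection{The triple product formula}
For vectors $v_1,v_2,v_3$ in the components of $\pi_1,\pi_2,\pi$ at a place $v$, put $I_v=\int_{G(\Q_v)}\prod_j\langle gv_j,v_j\rangle\,dg$. Ichino's formula \cite{Ic} expresses the squared period of three unit vectors as a constant times
\[
\frac{\zeta^S(2)^2L^S(1/2,\pi_1\otimes\pi_2\otimes\pi)}{L^S(1,\mathrm{Ad}\,\pi_1)L^S(1,\mathrm{Ad}\,\pi_2)L^S(1,\mathrm{Ad}\,\pi)}\prod_{v\in S}I_v,
\]
where $S$ consists of $\infty$ and the primes dividing $q$. We have $L^S(1,\mathrm{Ad}\,\pi)\preccurlyeq1$. By multiplicity one \cite{Pr,Lo}, $I_\infty=|\ell_\pi|^2$ for a continuous invariant trilinear form $\ell_\pi$.

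For $p^c\,\|\,q$ put $\bw_p=\sm01{p^c}0$, and let $\bw=\prod_{p\mid q}\bw_p$. Suppose that $v_1$ and $\bw_p^{-1}v_2$ are spherical and $v_3$ is the newvector, all of norm one. Then
\begin{equation}\label{Ip}
I_p\gg p^{-c},
\end{equation}
by \cite{Wo} for $c=1$ and \cite{Hu} for $c\ge2$.

The $K_0(p^c)$-fixed vectors form a line. Hence for $p\mid rs$ the newvector $v_3$ generates an irreducible representation of $J_p$, namely $\tau_p$. By Schur orthogonality,
\[
\Pi_p=\dim\tau_p\cdot\E_{g\in J_p}\,\overline{\langle gv_3,v_3\rangle}\,g
\]
is an orthogonal projection. It fixes the newvector of every member of $\mathcal F$. Put $\Pi=\prod_{p\mid rs}\Pi_p$.

For $\Phi=W_1\otimes W_2$ let $F_\Phi=\phi_{W_1}\cdot\bw\phi_{W_2}$, and extend this to $\Phi\in C_c^\infty(\R^\times\times\R^\times)$ by linearity and continuity. For any $W_\pi\in\pi_\infty$ of norm $O(1)$, Bessel's inequality now gives
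\begin{equation}\label{bessel}
\sum_{\pi\in\mathcal F}L(1/2,\pi_1\otimes\pi_2\otimes\pi)\,|\ell_\pi(\Phi,W_\pi)|^2\preccurlyeq q\,\|\Pi F_\Phi\|^2.
\end{equation}

\subsection{Oscillatory integrals}\label{osc}
We quote two estimates from \cite{Ho}. They concern operators $\alpha\mapsto\int e^{i\lambda\varphi(z,x)}w(z,x)\alpha(x)\,dx$, where $x\in\R$, $\lambda\ge1$, the phase $\varphi$ is smooth and real, and $w$ is smooth with compact support.
\begin{itemize}
\item If $z\in\R$ and $\varphi_{zx}\ne0$, the norm on $L^2$ is $O(\lambda^{-1/2})$.
\item (Carleson--Sj\"olin.) If $z\in\R^2$ and $\nabla_z\varphi_x$, $\nabla_z\varphi_{xx}$ are linearly independent, the norm from $L^4$ to $L^4$ is $O(\lambda^{-1/2+\eps})$.
\end{itemize}
Both bounds extend to functions with values in a Hilbert space.

\section{The archimedean triple product factor}\label{s3}

Let $\Omega_1,\Omega_2,\Omega_3$ be the Casimir eigenvalues of $\pi_1,\pi_2,\pi$, and put $\rho=|\Omega_3|^{1/2}=T_\pi+O(1)$. Let $u_0=1/2$ if $\Omega_3>0$ and $u_0=2$ if $\Omega_3<0$. On $I=[u_0-\frac14,u_0+\frac14]$, let $S$ be a primitive of $|u(1-u)|^{-1/2}$.

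\begin{lemma}\label{kernel}
Let $\rho$ be large. Suppose that $W\in C_c^\infty(\R^\times)$, and that $\Phi$ is supported where $y_1+y_2>0$ and $u=y_1/(y_1+y_2)\in I$. Then
\[
\ell_\pi(\Phi,W)=\iint\Phi(y_1,y_2)\,W(-y_1-y_2)\,\cK(u)\,d^\times y_1\,d^\times y_2,
\]
where, for constants $c_\pm$ with $\max|c_\pm|\gg\rho^{-1/2}$,
\[
\cK(u)=|u(1-u)|^{1/4}\sum_\pm c_\pm e^{\pm i\rho S(u)}+O\big(\rho^{-1}\max|c_\pm|\big).
\]
\end{lemma}

\begin{proof}
The form $\ell_\pi$ restricts to a distribution on $(\R^\times)^3$. It is annihilated by $y_1+y_2+y_3$ and is invariant under dilations. So it has the stated shape for some distribution $\cK$. By \eqref{kir}, the Casimir element acts on $\pi_{1,\infty}\otimes\pi_{2,\infty}$ as
\[
-y_1y_2(\partial_{y_1}-\partial_{y_2})^2+(y_1+y_2)(\Omega_1/y_1+\Omega_2/y_2).
\]
This operator is symmetric for $d^\times y_1\,d^\times y_2$, and therefore
\[
u(1-u)\cK''+\Big(\Omega_3-\frac{\Omega_1}u-\frac{\Omega_2}{1-u}\Big)\cK=0.
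\]
Thus $\cK$ is smooth. Since $\Omega_3u(1-u)>0$ on $I$, the asymptotic formula is the Liouville--Green approximation \cite[Chapter~6]{Ol}.

It remains to bound $c_\pm$ from below. Put
\[
(u_1,u_2,u_3)=(u_0,1-u_0,-1),\qquad (x_1,x_2,x_3)=(2\pi)^{-1}|u_1u_2|^{-1/2}(u_2,-u_1,0).
\]
Let $W_j$ be the unit vector proportional to
\[
w(y/\rho-u_j)\exp\big(-\pi(y-\rho u_j)^2/\rho\big)\,e(x_jy),
\]
where $w$ is a fixed bump function with small support that equals $1$ near $0$. Estimating trivially gives $\ell_\pi(W_1\otimes W_2,W_3)\ll\rho^{-1/4}\max|c_\pm|$. It therefore suffices to show that $I_\infty\gg\rho^{-3/2}$ for these vectors.

Define linear forms on the Lie algebra by
\[
\omega_j(\sE)=u_j,\qquad\omega_j(\sH)=u_jx_j,\qquad\omega_j(\sF)=d_j/u_j-u_jx_j^2,
\]
where $d_1=d_2=0$ and $d_3=-\operatorname{sgn}(\Omega_3)/4\pi^2$. They sum to zero, and $\omega_1,\omega_2$ are nilpotent and linearly independent. In particular their joint stabilizer is trivial, and their common kernel contains no nonzero nilpotent element.

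For bounded $X$ consider the self-adjoint operator $D_j(X)=\rho^{1/2}\big(X/2\pi i\rho-\omega_j(X)\big)$. Conjugate it by $e(x_jy)$ and pass to the variable $v=\rho^{-1/2}(y-\rho u_j)$. By \eqref{kir}, it becomes a fixed real linear combination of $v$ and $i\partial_v$, plus $\rho^{-1/2}$ times a differential operator. The coefficients of that operator and their derivatives are polynomially bounded in $v$ on the support of $W_j$. Hence, as $\rho\to\infty$, all moments of the spectral measure of $D_j(X)$ at $W_j$ converge to those of a centred, possibly degenerate, Gaussian. Since $\sum\omega_j=0$, the function $f(g)=\prod_j\langle gW_j,W_j\rangle$ has a positive limit at $g=\exp(\rho^{-1/2}X)$, for each fixed $X$.

Now suppose that $X$ and $\mathrm{Ad}(g^{-1})X$ are both bounded. Comparing the spectral measures of $X$ at $W_j$ and at $gW_j$, we get
\[
\langle gW_j,W_j\rangle\ll_A\big(1+\rho^{1/2}|\omega_j(\mathrm{Ad}(g^{-1})X-X)|\big)^{-A}.
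\]
For large $g$, take a nilpotent unit vector $X$ that is contracted by $\mathrm{Ad}(g^{-1})$. For $g$ in a compact set, use that the joint stabilizer is trivial. This gives
\[
f(g)\ll_A\big(1+\rho^{1/2}\min(1,\operatorname{dist}(g,1))\big)^{-A}.
\]
We also have $f(g)\ll\rho^{O(1)}\Xi(g)^{3-4\theta}$, where $\Xi$ is the Harish-Chandra function \cite[\S2.5.1]{MV}, and $\Xi^{2+\eps}$ is integrable. So the complement of a fixed neighbourhood of $1$ contributes $O(\rho^{-10})$ to $I_\infty$. By dominated convergence, $\rho^{3/2}I_\infty$ tends to a positive limit.
\end{proof}

\section{The finite places}\label{s4}

\subsection{A matrix over a finite field}
Let $\tau$ be an irreducible unitary representation of $\PGL_2(\F_p)$ that has a vector fixed by the diagonal torus, but none fixed by a Borel subgroup. The torus-fixed vectors then form a line. Translating a unit vector on this line gives vectors $v_{x,y}$, indexed by pairs of distinct points of $\mathbb P^1(\F_p)$.

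Let $R$ be the matrix with rows indexed by $(x,x')$ and columns by $(y,y')$, whose entry is $\langle v_{x',y'},v_{x,y}\rangle$ if $x\ne y$, $x'\ne y'$ and $(x,y)\ne(x',y')$, and is $0$ otherwise.

\begin{lemma}\label{sixj}
The operator norm of $R$ is $O(p^{1/2})$.
\end{lemma}

\begin{proof}
We may assume $p\ge5$. We have $v_{y,x}=\pm v_{x,y}$ and $\sum_yv_{x,y}=0$. So an entry has absolute value $1/(p-1)$ if $\{x,y\}$ and $\{x',y'\}$ share exactly one point. These entries have Hilbert--Schmidt norm $O(p^{1/2})$. The entries with $(x',y')=(y,x)$ form a matrix of norm $1$.

Let $R^\circ$ be the remaining part, in which the four points are distinct. Its entry is a function $\omega_\tau(z)$ of the cross ratio
\[
z=\frac{(x-x')(y-y')}{(x-y)(x'-y')}\ne0,1.
\]
Here $\omega_\tau(uu')=\langle n'(u')v_{0,\infty},n(u)v_{0,\infty}\rangle$. This formula also defines $\omega_\tau(1)=\pm1/(p-1)$.

The matrix $R^\circ$ commutes with the action of $\PGL_2(\F_p)$ on functions of pairs of distinct points. The trivial and Steinberg components consist of the functions $\beta(y)+\beta'(y')$. On these $R^\circ$ has norm $O(1)$, because $\sum_{y'}v_{x',y'}=0$ implies $\sum_{z\ne0,1}\omega_\tau(z)\ll1/p$. Every other constituent $\sigma$ occurs once and is of the same kind as $\tau$. Regrouping the four points replaces $z$ by $1/z$, so the eigenvalue on $\sigma$ is
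\begin{equation}\label{eig}
(p-1)\sum_{z\ne0}\omega_\tau(z)\omega_\sigma(1/z)+O(1/p).
\end{equation}

The representation $\tau$ is attached to a nontrivial character $\xi$ of $E^\times$, where $E=\F_p\times\F_p$ or $E=\F_{p^2}$. The vector $v_{0,\infty}$ is the normalized sum of the torus translates of a Whittaker vector. The formula for the Bessel function of $\tau$ \cite{PS} therefore gives
\[
\omega_\tau(z)=\frac{\pm1}{p(p-1)}\sum_{\substack{t\in E^\times,\ y_1,y_2\in\F_p^\times\\ y_1y_2=\pm z\mathrm N(t)}}\xi(t)\,e\Big(\frac{y_1+y_2+\operatorname{Tr}t}p\Big).
\]
Let $(E',\xi')$ belong to $\sigma$. The sum in \eqref{eig} equals
\[
\frac{\pm1}{p^2(p-1)^2}\sum_{x\in\F_p^\times}\mathrm{Kl}_4(\pm x)\,\mathrm{Kl}_{E\times E'}(x;\xi,\xi').
\]
The two factors are unnormalized Kloosterman sums for the algebras $\F_p^4$ and $E\times E'$. By \cite[Chapters 4, 7 and \S8.8]{Ka} they are, up to sign, trace functions of lisse, geometrically irreducible sheaves on $\mathbb G_m$ of rank $4$, weight $3$ and bounded conductor. The monodromy at $0$ is unipotent for the first sheaf. It is not unipotent for the second, since $\xi\ne1$. Thus the sheaves are not geometrically dual, and Deligne's theorem \cite{De} bounds the sum over $x$ by $O(p^{7/2})$. So \eqref{eig} is $O(p^{1/2})$.
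\end{proof}

\subsection{Regrouping the four factors}
For a positive integer $X$, let $\sM_X$ be the average of $n(x)$ over $x\in X^{-1}\widehat\Z$. For $\phi,\phi'$ spherical at the primes and a positive integer $U$, put
\[
\cA_{U,X}(\phi,\phi')=\big(\sM_X(\phi^u\,\overline{\phi'})\big)_{u\in U^{-1}\widehat\Z/\widehat\Z}.
\]
We give such tuples the Hilbert norm $(\E_u\|\cdot\|^2)^{1/2}$.

\begin{prop}\label{finite}
For $\phi_i,\phi_i'\in\pi_i$ spherical at the primes, there is an identity
\[
\big\langle\Pi(\phi_1\cdot\bw\phi_2),\,\phi_1'\cdot\bw\phi_2'\big\rangle=\sum\frac{c\sqrt{r'}}r\,\big\langle\cT\cA_{r's,sa}(\phi_1,\phi_1'),\,\cA_{r's,sb}(\phi_2',\phi_2)\big\rangle
\]
with $\preccurlyeq1$ terms. In each term $r'\mid r$, $a\mid d$, $b\mid d$, $0<c\le1$, and $\cT$ is an operator of norm $\preccurlyeq1$. These data do not depend on the four vectors.

One can arrange that $(a,b)=(1,d)$ in every term. Under hypothesis (i) of Theorem~\ref{thm2}, one can instead arrange that $a=b$ and $c/a\le d^{-1/2}$.
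\end{prop}

\begin{proof}
We prove such an identity at each $p\mid q$, with at most two terms. It will hold whatever the components of the vectors at the other places. Its operators will be matrices over the group algebra of $G(\Q_p)$, of norm $O(1)$. Operators belonging to different primes commute, so the identities can be applied one after another.

Fix $p$ and drop it from the notation. Put $F=\phi_1\cdot\bw\phi_2$ and $F'=\phi_1'\cdot\bw\phi_2'$, and let
\[
A_u=\phi_1^u\,\overline{\phi_1'},\qquad B_v=(\phi_2')^v\,\overline{\phi_2}.
\]

\emph{Case $p\mid r$.} Here $J$ is conjugate to $G(\Z_p)$. It acts on the vectors in question through $\PGL_2(\F_p)$, and $K_0(p^2)$ maps onto the torus. As the conductor is $p^2$, Lemma~\ref{sixj} applies to $\tau$. The vectors $\phi_1$ and $\bw\phi_2$ are fixed by opposite Borel subgroups, so their translates $\phi_{1,x}$ and $\phi_{2,y}$ are indexed by $\mathbb P^1(\F_p)$. We obtain
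\[
\langle\Pi F,F'\rangle=\frac{\dim\tau}{p^2(p+1)^2}\sum_{x\ne y,\ x'\ne y'}\langle v_{x',y'},v_{x,y}\rangle\,\big\langle\phi_{1,x}\overline{\phi'_{1,x'}},\ \phi'_{2,y'}\overline{\phi_{2,y}}\big\rangle,
\]
with $\dim\tau\le p+1$. The function $\phi_{1,x}\overline{\phi'_{1,x'}}$ is a translate of $A_0$ if $x=x'$. Otherwise it is a translate of each $A_u$ with $u\in p^{-1}\Z_p^\times$, and we average over these $u$. The same applies to $B_v$. The terms with $(x,y)=(x',y')$ thus give the term $r'=1$, with coefficient $p^{-1}$. By Lemma~\ref{sixj}, the others give the term $r'=p$, with coefficient $p^{-3}\cdot p^{1/2}\cdot p^2=p^{-1/2}$.

\emph{Case $p\nmid r$.} Let $P$, $D$ and $Q=P^3D$ be the $p$-parts of $s$, $d$ and $q$. We first claim that
\begin{equation}\label{muv}
\langle\Pi F,F'\rangle=\frac1P\sum_{u,v\in P^{-1}\Z_p/\Z_p}m(u,v)\,\langle A_u,\bw B_v\rangle
\end{equation}
for a matrix $m$ of norm $O(1)$. For $P=1$ there is no projection, and this is clear.

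Let $P>1$. The Iwahori factorization of $J$ gives \eqref{muv} with
\[
m(u,v)=P^{-1}\dim\tau\cdot\overline{\langle n(u)v_3,n'(Qv)v_3\rangle}.
\]
The newvector $v_3$ is a multiple of the indicator function of $\Z_p^\times$. Hence the Gram matrix of the $n(u)v_3$ has norm at most $2$, and so does that of the $n'(Qv)v_3=\pm\bw n(v)v_3$. It remains to see that $\dim\tau\le P$.

For $j=0,1$, the group $J_j=1+\sm{P\Z_p}{p^{-j}\Z_p}{Q\Z_p}{P\Z_p}$ is normal in $J$, because $pP^2\mid Q$. The vector $v_3$ is fixed by $J_0$ and has average zero over $J_1=n(p^{-1}\Z_p)J_0$. The same is then true of every vector in $\tau$. So $\tau$ consists of functions on $\Z_p^\times/(1+P\Z_p)$, and the claim follows.

Both $A_u$ and $B_v$ are fixed by $n'(P^2\Z_p)$. Let $x,y\in(PD)^{-1}\Z_p$, and suppose that $z=1-Qxy$ is a unit. From $n(-x)n'(Qy)=n'(Qy/z)\,a(z^2)\,n(-x/z)$ we get
\begin{equation}\label{shift}
\langle n(x)A_u,\,\bw n(y)B_v\rangle=\langle A_{u/z^2},\,\bw B_v\rangle.
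\end{equation}
Suppose that $P>1$ and $D=ab$. Average \eqref{shift} over $x\in(Pa)^{-1}\Z_p$ and $y\in(Pb)^{-1}\Z_p$. As $z\equiv1\bmod P$, this inserts $\sM_{Pa}$ and $\sM_{Pb}$ into \eqref{muv}. For $P=1$ and $(a,b)=(1,D)$, do the same with $x=0$. This settles the first alternative. It also settles the second when $P>1$ and $D$ is a square.

Under (i), two situations remain: $P>1$ with $D=a^2/p$, and $P=1$ with $D=a^2$. In both, $p\mid a$. Average over $x,y\in(Pa)^{-1}\Z_p$. Decompose the function $u\mapsto A_u$ orthogonally into parts $A^\chi_u$ that transform under $\Z_p^\times$ by characters $\chi$, and extend $\chi^2$ by zero to nonunits. By \eqref{shift},
\[
\langle A^\chi_u,\bw B_v\rangle=c_0\,\E_{x,y}\,\chi^2(z)\,\langle n(x)A^\chi_u,\,\bw n(y)B_v\rangle,\qquad 1\le c_0\le2.
\]
The factor $\chi^2(z)$ depends only on the residues $x_0,y_0$ of $Pax,Pay$ modulo $p$. So we may insert $\sM_{Pa/p}$ on both sides. Regard this factor as an integral kernel on $\F_p$ with the probability measure. There are three possibilities.
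\begin{itemize}
\item It is $e(\lambda x_0y_0/p)$ with $\lambda\ne0$, and has norm $p^{-1/2}$.
\item It is $\chi^2(1-x_0y_0)$ with $\chi^2\ne1$. It has norm $O(p^{-1/2})$, by the size of Jacobi sums.
\item It is the constant $1$ or the indicator function of $x_0y_0\ne1$. It equals $1$ plus a kernel of norm at most $1/p$.
\end{itemize}
The constant kernel produces $\sM_{Pa}$ on both sides. We obtain one term with parameters $(c,a,b)=(1,a,a)$, and one with $(p^{-1/2},a/p,a/p)$. If $P=1$, only the third possibility occurs, and $p^{-1/2}$ improves to $p^{-1}$. In every term the ratio of the first two parameters is at most $D^{-1/2}$.
\end{proof}

\section{A box norm estimate}\label{s5}

\subsection{Setting and statement}
A \emph{length} is a pair $U=(U_f,U_\infty)$, where $U_f$ is a positive integer and $U_\infty\ge1$ is real, both at most $C^{O(1)}$. Let $\mu_U$ be the product of the Haar probability measure on $U_f^{-1}\widehat\Z$ and the Gaussian measure $U_\infty^{-1}e^{-\pi u^2/U_\infty^2}du$. The operator $\sM_U=\int n(u)\,d\mu_U(u)$ is positive. It decreases when $U_\infty$ increases or $U_f$ is replaced by a multiple. Define
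\begin{equation}\label{box}
\cB_{\phi,\phi'}(U,V)=\int\big\langle\sM_V(\phi^u\overline{\phi'}),\,\phi^u\overline{\phi'}\big\rangle\,d\mu_U(u)=\int\big\langle\sM_U(\phi^x\overline\phi),\,(\phi')^x\overline{\phi'}\big\rangle\,d\mu_V(x).
\end{equation}
The two expressions agree on expanding. Thus $\cB_\phi=\cB_{\phi,\phi}$ is symmetric in $U,V$ and decreasing in each, and $\cB_{\phi,\phi'}^2\le\cB_\phi\cB_{\phi'}$.

\begin{prop}\label{boxprop}
Let $\phi$ be standard, and let $r$ be squarefree and coprime to $sa$. Then
\[
\cB_\phi\big((rs,\kappa),(sa,\Delta)\big)\preccurlyeq\frac1{sa\Delta}+\frac{r^{2\theta}}{rs\kappa}\Big(1+\frac{\kappa^{2\theta}}\Delta\Big).
\]
If both archimedean averages are omitted, the bound holds with $\kappa=\Delta=1$ for $\phi=\phi_W$ with any fixed smooth vector $W$.
\end{prop}

The last assertion is proved by leaving out the real place everywhere below.

\subsection{A $p$-adic Carleson--Sj\"olin inequality}

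\begin{lemma}\label{CS}
Let $P=p^k$ with $k\ge1$. For a function $\alpha$ on $\Z/P\Z$, put
\[
S(b,\xi)=\sum_{x\bmod P,\ p\,\nmid\,x-b}\alpha(x)\,e\Big(\frac{\xi\,\overline{(x-b)}}P\Big).
\]
The mean of $|S|^4$ over $b\in\Z/P\Z$ and $\xi\in(\Z/P\Z)^\times$ is $O(k^2P^2\,\E|\alpha|^4)$.
\end{lemma}

\begin{proof}
First let $k=1$. We may take $p$ odd. Then
\[
\sum_{b,\xi}|S|^4=\sum_{x_1,\dots,x_4}\alpha(x_1)\alpha(x_2)\overline{\alpha(x_3)\alpha(x_4)}\,\big(p(\nu-1)+O(1)\big),
\]
where $\nu$ counts the roots $b\notin\{x_1,\dots,x_4\}$ of
\[
(x_3-x_1)(x_2-b)(x_4-b)+(x_4-x_2)(x_1-b)(x_3-b).
\]
This polynomial vanishes identically only if $\{x_1,x_2\}=\{x_3,x_4\}$. Its discriminant is $4\prod_{i\le2<j}(x_i-x_j)$. Outside $O(1)$ hyperplanes, $\nu-1$ is the Legendre symbol of the discriminant. Replacing $\nu-1$ by that symbol everywhere, and dropping the $O(1)$, costs $O(p^4\,\E|\alpha|^4)$.

What remains is $p$ times the trace of a product of eight matrices. Four are diagonal with entries $\alpha$ or $\bar\alpha$, and four are convolutions by the Legendre symbol, of norm $p^{1/2}$. H\"older's inequality for Schatten norms bounds the trace by $p^2\sum|\alpha|^4$, as required.

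Now let $k\ge2$. Expand $|S|^2$ as a sum over $x,x'$, and write $t=1/(x-b)$, $t'=1/(x'-b)$. Let $\Sigma_j$ be the part with $p^j\,\|\,x'-x$, for $0\le j\le k-2$, and let $\Sigma_*$ be the rest. It suffices to show that each part has mean square $O(P^2\,\E|\alpha|^4)$.

We have $\Sigma_*=\sum_{x\bmod P/p}|\widehat\alpha_x(\xi t^2)|^2$, the sum being over $x\not\equiv b\bmod p$, where
\[
\widehat\alpha_x(\eta)=\sum_{h\bmod p}\alpha(x+hP/p)\,e(-\eta h/p).
\]
Put $m_x=\sum_h|\alpha(x+hP/p)|^2$. If $x\not\equiv x'\bmod p$, the map $(b,\xi)\mapsto(\xi t^2,\xi t'^2)$ is at most two-to-one modulo $p$. The product of the terms for $x$ and $x'$ then has mean $O(m_xm_{x'})$. If $x\equiv x'\bmod p$, its mean is $O(p\,m_xm_{x'})$. Summing over $x,x'$ gives the bound for $\Sigma_*$.

For $\Sigma_j$, write $x'=x+p^jh$, $M=P/p^j$, $\delta=htt'=p^{-j}(t-t')$ and $\varphi=\xi\delta$. Then
\[
\Sigma_j=p^j\sum_{x,h\bmod M}\beta(x,h)\,e(\varphi/M).
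\]
Here $h$, $x-b$ and $x'-b$ are units, and $\beta$ is an average of values $\alpha(x)\overline{\alpha(x')}$, so that $\sum|\beta|^2\le M^2\,\E|\alpha|^4$. We must show that the matrix $e(\varphi/M)$, with rows $(b,\xi)$ and columns $(x,h)$ modulo $M$, has norm $O(M)$. We compute
\[
\partial_\xi\varphi=\delta,\qquad\partial_b\varphi=-\partial_x\varphi=\xi\delta(t+t'),\qquad\partial_h\varphi=\xi t'^2.
\]

Let $p$ be odd. For given $(b,\xi)$, the gradient $\nabla_{b,\xi}\varphi$ modulo any power of $p$ determines $\delta$ and $2t$, hence $(x,h)$, modulo that power. So if the difference of two column indices is exactly divisible by $p^l$, their phases differ by $p^l$ times a function of $(b,\xi)$ with no critical point modulo $p$. These columns are orthogonal if $p^{l+2}\mid M$.

The Gram matrix of the columns thus splits into blocks indexed by $(x,h)$ modulo $M/p$. Each block is a convolution on $\F_p^2$. Its eigenvalues are $M^2$ times the sizes of the fibres of $(b,\xi)\mapsto\nabla_{x,h}\varphi$ modulo $p$. Since $-\partial_x\varphi/\partial_h\varphi=ht(2+p^jht)$, each fibre has at most two points. This proves the bound.

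For $p=2$, the same argument shows that two columns are orthogonal if $2^{l+4}\mid M$. Each row of the Gram matrix then has $O(1)$ nonzero entries, which suffices.
\end{proof}

\subsection{Equal lengths}

\begin{lemma}\label{U2}
For standard $\phi$ and $U=(s,X)$ we have $\cB_\phi(U,U)\preccurlyeq(sX)^{-1}$.
\end{lemma}

\begin{proof}
For $\xi=(\xi_f,\xi_\infty)\in\Z/s\Z\times\R$, put $\phi_\xi=\int\psi(-\xi u)\,\phi^u\,d\mu_U(u)$. Fourier inversion and the invariance of the measure on $[G]$ give
\begin{equation}\label{four}
\cB_{\phi,\phi'}(U,U)=2X\sum_{\xi_f}\int\|\phi_\xi\,\phi'_\xi\|_2^2\,d\xi_\infty.
\end{equation}
Passing from $\phi$ to $\phi_\xi$ multiplies the Kirillov function at infinity by $e^{-\pi X^2(y-\xi_\infty)^2}$. At $p^k\,\|\,s$ it restricts the spherical function $W_p$ to $\xi_f+p^k\Z_p$.

Let $\lambda$ denote the Hecke eigenvalues of $\phi$. If $p^j\,\|\,\xi_f$ with $j<k$, the restricted function is $\lambda(p^j)p^{-j/2}$ times a translate of the one for a unit class modulo $p^{k-j}$. If $p^k\mid\xi_f$, it is
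\[
p^{-k/2}\big(\lambda(p^k)\,a(p^{-k})-p^{-1/2}\lambda(p^{k-1})\,a(p^{-k-1})\big)W_p.
\]
Since $\lambda(n)^4n^{-2}\ll n^{-1}$, it suffices to prove that, for every $s$,
\begin{equation}\label{L4}
\E_{\xi_f\in(\Z/s\Z)^\times}\int\|\phi_\xi\|_4^4\,d\xi_\infty\preccurlyeq(sX)^{-2}.
\end{equation}

Let $\mathbf X$ be the idele with components $X$ at $\infty$, $p^{-k}$ at $p^k\,\|\,s$, and $1$ elsewhere. Substitute $u=\mathbf Xt$ and use a partition of unity in $t$. Then $\phi_\xi$ becomes a combination, of total mass $\preccurlyeq1$, of translates of functions
\[
\int w(t_\infty)\,\psi(-\xi\mathbf Xt)\,n(t)a(\mathbf X^{-1})\phi\,dt,
\]
where $t$ runs over $[1,2]\times\prod_{p\mid s}\Z_p^\times$ and $w$ is a bump function with bounded derivatives. To compute the $L^4$-norm of such a function, we may evaluate it at $g\,n(b)w_0$ and average over $b\in[0,1]\times\prod_{p\mid s}\Z_p$. We have
\[
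n(b)\,w_0\,n(t)\,a(\mathbf X^{-1})=n(b-1/t)\,a(\mathbf X^{-1})\,h_t,\qquad h_t=\sm{1/t}0{\mathbf X^{-1}}t.
\]
The finite components of $h_t$ fix $\phi$. Expand $w(t_\infty)h_t\phi$ in a Fourier series in $t_\infty$. Its coefficients $\phi_{(j)}$ have rapidly decreasing sup norms. For fixed $g$ and $j$, we are applying a tensor product of local operators to the bounded function $x\mapsto\phi_{(j)}(g\,n(x)a(\mathbf X^{-1}))$, where $x=b-1/t$.

At $p$, the operator is $p^{-k}$ times that of Lemma~\ref{CS}. At infinity it has the phase $X\xi_\infty/(x-b)$, and the derivatives of its amplitude grow polynomially in $j$. The gradient of $\xi_\infty/(x-b)$ in $(b,\xi_\infty)$ is $(\xi_\infty t^2,-t)$, which traces a parabola. Hence the Carleson--Sj\"olin inequality applies for $\xi_\infty$ in a fixed compact subset of $\R^\times$. Norms from $L^4$ to $L^4$ multiply under tensor products, and \eqref{L4} follows for this range of $\xi_\infty$.

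Outside a suitable compact subset of $\R^\times$, the archimedean Kirillov function of $\phi_\xi$ and its derivatives are $O((X+|\xi_\infty|)^{-10})$. There it is enough to use the operators at the finite places.
\end{proof}

\subsection{Proof of Proposition~\ref{boxprop}}
Put $U=(rs,\kappa)$ and $V=(sa,\Delta)$, and use the second expression in \eqref{box}.

\emph{Step 1: the finite places.} As $\pi_i$ has no self-twist, the projection of $\phi^x\bar\phi$ to the one-dimensional representations is the constant $\langle\phi^x,\phi\rangle$. If $x_f$ has denominator $n$, this constant is $\preccurlyeq n^{-1+2\theta}(1+|x_\infty|)^{-2}$. Its contribution is
\[
\preccurlyeq\frac1{sa\Delta}\sum_{n\mid sa}n^{-1+4\theta}\preccurlyeq\frac1{sa\Delta}.
\]
Let $\mathsf P$ be the complementary projection, and put $v_x=\sM_s\mathsf P(\phi^x\bar\phi)$. This vector is spherical at each $p\mid r$. The bound $O(p^{-1+2\theta})$ for spherical functions at $n(1/p)$ shows that $\sM_r$ multiplies squared norms by $\preccurlyeq r^{-1+2\theta}$. It remains to prove
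\begin{equation}\label{goal}
\int\langle\sM_{(1,\kappa)}v_x,v_x\rangle\,d\mu_V(x)\preccurlyeq\frac1{s\kappa}\Big(1+\frac{\kappa^{2\theta}}\Delta\Big).
\end{equation}
If $\kappa\le Z^3\Delta$, drop $\mathsf P$ and use monotonicity and Lemma~\ref{U2} with $X=\min(\kappa,\Delta)$. So assume $\kappa>Z^3\Delta$.

\emph{Step 2: small shifts.} Decompose the range of $\mathsf P$ under $G(\R)$, and use Kirillov models for the constituents. Let $\mathsf Q_X$ be the projection to $|y|\le1/X$. Up to a negligible error, we may restrict \eqref{goal} to $|x_\infty|\le Z\Delta$ and bound its integrand by $\|\mathsf Q_{\kappa/Z}v_x\|^2$.

Call a family $v'_x$ \emph{admissible} if it is a finite sum of terms $\sM_s\mathsf P((\phi')^x\overline{\phi''})$, with $\phi',\phi''$ standard and with coefficients that are bounded functions of $x$. Lemma~\ref{U2} and the properties stated after \eqref{box} give, for $X\ge1$,
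\begin{equation}\label{adm}
\int_{|x_\infty|\le X}\|\mathsf Q_Xv'_x\|^2\,d\mu_V(x)\preccurlyeq\frac X\Delta\cdot\frac1{sX}=\frac1{s\Delta}.
\end{equation}
At the real place,
\begin{equation}\label{comm}
\sH\,n(x)=n(x)(\sH+x\sE),\qquad \sF\,n(x)=n(x)(\sF-2x\sH-x^2\sE).
\end{equation}
So for $|x_\infty|\le Z$, each fixed derivative of $v_x$ is $Z^{O(1)}$ times an admissible family. Admissible families are supported on $y\ll1$, so the proof of \eqref{adm} bounds the integral of their squared norms over $|x_\infty|\le Z$ by $\preccurlyeq1/(s\Delta)$. We also have $W(y)\ll|y|^{1/2-\theta-\eps}\mathcal S(W)$ for a Sobolev norm $\mathcal S$ of fixed order \cite[\S3.2.3]{MV}. This range therefore contributes $\preccurlyeq\kappa^{-1+2\theta}/(s\Delta)$ to \eqref{goal}.

\emph{Step 3: large shifts.} Let $X/2\le|x_\infty|\le X$, where $Z\le X\le Z\Delta$. By \eqref{comm}, the operators $X^{-1}\sH$ and $X^{-2}\sF$ preserve admissibility. In a term of an admissible family, replace $\phi'$ by $\sE^{-2}\phi'$ and apply $x_\infty^{-2}(\sH^2-\sH)=x_\infty^{-2}(\Omega-\sE\sF)$. This recovers the term, up to $X^{-1}$ times an admissible family. Hence every admissible family has the form
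\[
X^{-2}\Omega v'_x+\sE v''_x+X^{-1}v'''_x
\]
with $v',v'',v'''$ admissible. On the subspace where $|\Omega|\le X^2/Z$ and $|y|\le1/X$, each of the three operators has norm $O(1/Z)$. By iteration, the projection of $v_x$ to this subspace is negligible.

Now let $W$ be the component of $v_x$ in a constituent with $|\Omega|>X^2/Z$. The function $f(t)=e^{-t/2}W(\pm e^t)$ satisfies
\[
f''-(\Omega+\tfrac14)f=\mp2\pi i\,e^{t/2}(\sF W)(\pm e^t).
\]
Put $\nu=|\Omega+\frac14|^{1/2}\gg X/Z^{1/2}$. For $t\le t_0$ we obtain
\[
|f(t)|\le|f(t_0)|+\frac{|f'(t_0)|}\nu+\frac{2\pi}\nu\int_{-\infty}^{t_0}e^{t'/2}\,|(\sF W)(\pm e^{t'})|\,dt'.
\]
For the principal series this is variation of constants. For the discrete series, $f$ is bounded at $-\infty$, and we use the Dirichlet Green function of $(-\infty,t_0]$, which is at most $1/\nu$. Square, average over $t_0\in[-1-\log X,-\log X]$, and apply Cauchy--Schwarz to the integral. This gives
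\[
\sup_{t\le-1-\log X}|f(t)|^2\preccurlyeq X\big(\|\mathsf Q_XW\|^2+\|\mathsf Q_XX^{-1}\sH W\|^2+\|\mathsf Q_XX^{-2}\sF W\|^2\big).
\]
Moreover $\|\mathsf Q_{\kappa/Z}W\|^2\ll(Z/\kappa)\max_\pm\sup|f|^2$. Summing over the constituents and using \eqref{adm}, we find that this range contributes $\preccurlyeq X/(\kappa s\Delta)\preccurlyeq1/(s\kappa)$. Summing over dyadic $X$ proves \eqref{goal}. \qed

\section{Proof of the main results}\label{s6}

\subsection{Reduction to box norms}\label{red}
Let $\mathcal L$ be the left side of \eqref{moment}. We first show that, for large $T$, there are standard $\phi_1,\phi_2$ such that
\begin{equation}\label{key}
\mathcal L\preccurlyeq1+qTH\max\frac{c\sqrt{r'\kappa}}r\,\cB_{\phi_1}\big((r's,\kappa),(sa,T/\kappa)\big)^{1/2}\,\cB_{\phi_2}\big((r's,\kappa),(sb,T/\kappa)\big)^{1/2}.
\end{equation}
The maximum is over $1\le\kappa\le T/H$ and over the terms of Proposition~\ref{finite}. Here we split $\mathcal F$ according to the sign of $\Omega_3$ and to which of $|c_\pm|$ is larger, and treat each of the four parts separately.

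Fix a small $\eta>0$. After subdividing the window, we may assume $H\le\eta^2T$. Put $M=\eta T/H\ge1/\eta$. Let $w\ge0$ be a bump function on $[-1,1]$. For $(z_1/T,z_2/T)$ in a small fixed neighbourhood of $(u_0,1)$, set
\[
\Phi_z(y_1,y_2)=w\Big(\frac{y_1-z_1}M\Big)\,w(y_1+y_2-z_2)\,e^{\mp iTS(u)},\qquad W_z(y)=T^{1/2}w(-y-z_2),
\]
where $u=y_1/(y_1+y_2)$. Then $\|W_z\|\asymp1$. On the support of $\Phi_z$, the function $(\rho-T)S(u)$ varies by $O(HM/T)=O(\eta)$. So the larger term in Lemma~\ref{kernel} is integrated without cancellation. The other term is smaller by a factor $O(1/M)$, by partial integration. Thus $|\ell_\pi(\Phi_z,W_z)|\gg MT^{-2}$. Averaging \eqref{bessel} over $z$ gives
\begin{equation}\label{avg}
\mathcal L\preccurlyeq\frac{qT^2}{M^2}\iint\|\Pi F_{\Phi_z}\|^2\,dz.
\end{equation}

Let $\phi_1,\phi_2$ be standard forms whose Kirillov functions $V_1,V_2$ equal $1$ near $u_0$ and $1-u_0$, respectively. The function $V_i(y/T)e(xy)$ is the Kirillov function of $a(1/T)\phi_i^{Tx}$. We may ignore the common translation by $a(1/T)$. Let $\varpi$ be a real bump function equal to $1$ near $0$, and put
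\[
\alpha_i(y)=\int\varpi(x/Z)\,e(-xy)\,\phi_i^{Tx}\,dx.
\]
The derivatives of $\Phi_z$ are bounded. By Fourier inversion, $F_{\Phi_z}=\iint\Phi_z(y_1,y_2)\,\alpha_1(y_1)\cdot\bw\alpha_2(y_2)\,dy$ up to a negligible error.

Insert redundant smooth cutoffs in $y_1/T$ and $y_2/T$, and extend the $z$-integral to $\R^2$. The factor $w(y_1+y_2-z_2)$ is a convolution in $z_2$, which we remove by Young's inequality. On opening the square, the integral in \eqref{avg} is then
\begin{equation}\label{diff}
\ll M\int_{|h|\le2M}\Big|\iint k_h(y_1,y_2)\,\big\langle\Pi\big(\alpha_1(y_1+h)\cdot\bw\alpha_2(y_2)\big),\ \alpha_1(y_1)\cdot\bw\alpha_2(y_2+h)\big\rangle\,dy\Big|\,dh,
\end{equation}
again up to a negligible error. Here $k_h$ is a smooth cutoff in $(y_1/T,y_2/T)$ times
\[
\exp\Big(\mp iT\int_0^h|(y_1+t)(y_2+h-t)|^{-1/2}\,dt\Big).
\]
Restrict to a dyadic range $1+|h|\asymp\kappa$. In the variables $y_i/T$, the phase is $h$ times a function with bounded derivatives and mixed derivative of size $\asymp1$. By \S\ref{osc}, the kernel $k_h$ has norm $O(T\kappa^{-1/2})$ on $L^2(\R)$. Its Fourier transform is negligible when either frequency exceeds $Z\kappa/T$.

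Apply Proposition~\ref{finite} to the inner product in \eqref{diff}. For $i=1,2$, and with $\cA$ the corresponding map, we have
\[
\cA\big(\alpha_i(y+h),\alpha_i(y)\big)=\int e(-\xi(y+h))\,\mathsf m_{\xi,h}\,\cA(\phi_i^{T\xi},\phi_i)\,d\xi,
\]
where
\[
\mathsf m_{\xi,h}=\int\varpi(x/Z)\,\varpi((x+\xi)/Z)\,e(-xh)\,n(Tx)\,dx.
\]
We may truncate to $|\xi|\le Z\kappa/T$. Where $n(x)$ acts by $e(\nu x)$, the operator $\mathsf m_{\xi,h}$ acts by a scalar that is $O_A(Z(1+Z|h-T\nu|)^{-A})$. Hence, up to a negligible error, $\int_{|h|\ll\kappa}\mathsf m_{\xi,h}^*\mathsf m_{\xi,h}\,dh\preccurlyeq\sM_{(1,T/\kappa)}$ as positive operators. By Plancherel, the truncated function for $i=1$ has squared $L^2$-norm in $(y,h)$
\[
\preccurlyeq\frac\kappa T\,\cB_{\phi_1}\big((r's,Z\kappa),(sa,T/\kappa)\big)\le\frac\kappa T\,\cB_{\phi_1}\big((r's,\kappa),(sa,T/\kappa)\big),
\]
and likewise for $i=2$ with $b$ in place of $a$. Now use the bound for $k_h$, and Cauchy--Schwarz in $h$. As $T^2/M\asymp TH$, we arrive at \eqref{key}.

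For bounded $T$ we argue directly. If $\pi_\infty$ belongs to the principal or complementary series, then $\ell_\pi\ne0$, because $I_\infty$ is a nonzero multiple of the square of a Rankin--Selberg integral; see \cite[Lemma~3.4.2]{MV} and \cite[\S3.2]{BJN}. If $\pi_\infty$ is one of the finitely many relevant discrete series, then $\ell_\pi\ne0$ whenever the central value is nonzero \cite{HK}. By continuity and compactness, finitely many fixed pure tensors $\Phi$ suffice in \eqref{bessel}. Proposition~\ref{finite} then gives \eqref{key} with $\kappa=1$ and without the archimedean averages. This case is covered by the last sentence of Proposition~\ref{boxprop}.

\subsection{Proof of Theorem~\ref{thm2}}
Note that $C/K=qTH/(rs)$. Under (i), take $a=b$ in \eqref{key}. Proposition~\ref{boxprop} gives
\[
\mathcal L\preccurlyeq\frac CK\max_{r',\kappa}\sqrt{r'\kappa}\,\Big(\frac\kappa{T\sqrt d}+(r'\kappa)^{-1+2\theta}\Big)\ll\frac CK\Big(\frac{\sqrt{rT}}{\sqrt{dH^3}}+1\Big)=\sqrt{CK}+\frac CK,
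\]
where the last step uses \eqref{fact}.

Under (ii), take $(a,b)=(1,d)$, and put $\mathcal E=\kappa^{-1}+\kappa^{2\theta}/T$. Then
\[
\mathcal L\preccurlyeq\frac CK\max_\kappa\kappa^{1/2}\Big(\frac\kappa T+\mathcal E\Big)^{1/2}\Big(\frac\kappa{Td}+\mathcal E\Big)^{1/2}\ll\frac CK\max_\kappa\Big(\frac{\kappa^{3/2}}{T\sqrt d}+1+\frac{\kappa^{1+\theta}}T\Big).
\]
The first two terms are as before. The third is at most $1$, because $\kappa\le T/H\le T^{64/71}$. \qed

\subsection{Proof of Theorem~\ref{thm1}}
Choose the $\tau_p$ so that $\pi_3\in\mathcal F$, and drop the other terms in \eqref{moment}. For (a), use (ii) with $r=s=1$ and $H=(T/q)^{1/3}$. For (b), use (i) with $s=q^{1/3}$ and $H=T^{1/3}$. In both cases $K=C^{1/3}$.

If $q=m^2$, then (i) holds for every factorization \eqref{fact}. Let $r$ be the product of the primes that divide $m$ exactly once, and take $s$ maximal. Since $\lfloor2n/3\rfloor\ge n/2$ for $n\ge2$, we have $m^{1/2}\le rs\le m$. As $H$ varies, $K$ runs through $[rs,rsT]$. If this interval contains $C^{1/3}$, we get \eqref{weyl}. If it lies below $C^{1/3}$, the choice $H=1$ gives the bound $C/(rsT)\le m^{3/2}T$. If it lies above, the choice $H=T$ gives $\sqrt{Crs}\le m^{3/2}T$. This proves \eqref{burgess}, which contains (c).

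Finally, a squarefree $m$ with no prime factor larger than $y$ has a divisor $r$ in $[m^{2/3}y^{-1/3},m^{2/3}y^{2/3}]$. Use this $r$ with $s=1$ and $H=T^{1/3}$. \qed

\subsection{Proof of Theorem~\ref{thm3}}
The representations $\pi=\chi|\cdot|^{it}\boxplus\bar\chi|\cdot|^{-it}$ have conductor $q=m^2$, and their types $\tau_p$ do not depend on $t$. By unfolding and \cite[Lemma~3.4.2]{MV}, the triple product formula holds for the corresponding Eisenstein series, with
\[
|L^S(1/2+it,\pi_1\otimes\pi_2\otimes\chi)|^2\,/\,|L^S(1+2it,\chi^2)|^2
\]
in place of $L^S(1/2,\pi_1\otimes\pi_2\otimes\pi)/L^S(1,\mathrm{Ad}\,\pi)$. We have $L^S(1+2it,\chi^2)\preccurlyeq1+1/|t|$. The continuous part of Bessel's inequality gives the analogue of \eqref{bessel}, and the rest of the proof is unchanged. Hence
\[
\int_{T\le1+|t|\le T+H}|L(1/2+it,\pi_1\otimes\pi_2\otimes\chi)|^2\min(1,t^2)\,dt\preccurlyeq\frac CK+\sqrt{CK}.
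\]
Choose $r,s,H$ as in the proof of Theorem~\ref{thm1}.

By the functional equation, the squared value at a point within $1/\log C$ of the critical line is $\preccurlyeq1$ plus the second moment over a neighbouring interval of length $Z$; see \cite[p.~63]{Go}. This finishes the proof for $|t|\ge2Z$. For smaller $|t|$, apply the same inequality to $z\,L(1/2+z,\pi_1\otimes\pi_2\otimes\chi)$, and use the maximum principle in $|z|\le1/\log C$. \qed

\subsection{Proof of Theorem~\ref{thm4}}
We may assume that $T$ is large. Put $C=T^2$, $H=N^{2/3}T^{1/3}$ and $\mathbf K=\prod_{p\mid N}G(\Z_p)$. A standard form in $\pi_i$ now has as its finite part the normalized newvector translated by $\prod_{p\mid N}\sm01p0$. Let $\Pi$ be the average over $\mathbf K$. By \eqref{Ip}, with the roles of the three representations permuted, \eqref{bessel} holds for $F_\Phi=\phi_{W_1}\phi_{W_2}$, with $N$ in place of $q$. Lemma~\ref{kernel} is uniform for bounded $\Omega_1,\Omega_2$. Proposition~\ref{finite} is replaced by
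\[
\langle\Pi(\phi_1\phi_2),\phi_1'\phi_2'\rangle=\E_{k\in\mathbf K}\big\langle k\phi_1\cdot\overline{\phi_1'},\ \phi_2'\cdot\overline{k\phi_2}\big\rangle.
\]
Put $\cB^*_{\phi,\phi'}(X,Y)=\E_k\,\cB_{k\phi,\phi'}((1,X),(1,Y))$. The argument of \S\ref{red} bounds the sum in the theorem by
\begin{equation}\label{keyN}
\preccurlyeq1+NTH\max_{\kappa\le T/H}\ \max_{i=1,2}\ \kappa^{1/2}\,\cB^*_{\phi_i,\phi_i}(\kappa,T/\kappa).
\end{equation}
In the second expression in \eqref{box}, the average over $k$ replaces $\sM_U$ by the positive operator $\Pi\sM_U$. So monotonicity and the Cauchy--Schwarz inequality persist for $\cB^*$.

In place of the boundedness of $\phi$ we use
\begin{equation}\label{sup}
\sup_g\,\E_k|\phi(gk)|^2\preccurlyeq1.
\end{equation}
It suffices to prove this for the newform, with $k$ varying only at the primes dividing $N_i$, and with $g$ in a Siegel domain at height $y\gg1$. The newform is an eigenfunction of the Atkin--Lehner involutions. Hence the average is
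\[
\ll\frac1{N_i}\sum_{M\mid N_i}\ \sum_{b\bmod M}\Big|\sum_{n\ne0}\frac{\lambda(|n|)}{\sqrt{|n|}}\,W\Big(\frac{ny}M\Big)\,e\Big(\frac{n(x+b)}M\Big)\Big|^2,
\]
where $W$ is a rotation of the archimedean vector and so is bounded and rapidly decreasing. Orthogonality in $b$ and the Rankin--Selberg bound give \eqref{sup}.

Now follow the proof of Lemma~\ref{U2}, starting from \eqref{four}, with functions taking values in $L^2(\mathbf K)$. By \eqref{sup} it gives $\cB^*_{\phi,\phi'}(X,X)\preccurlyeq1/X$. Steps 1--3 of the proof of Proposition~\ref{boxprop} therefore apply to $k\phi^x\cdot\bar\phi$, on average over $k$, with $r=s=a=1$ and with $(T/\kappa,\kappa)$ in place of $(\kappa,\Delta)$.

The constant term gains a factor $1/N$. Indeed, at $p\mid N$ the normalized matrix coefficient on $G(\Z_p)$ is $O(p^{-1+2\theta})$ outside a subgroup of index $p+1$, so its mean square is $O(1/p)$. We conclude that
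\[
\cB^*_{\phi,\phi}(\kappa,T/\kappa)\preccurlyeq\frac1{N\kappa}+\frac\kappa T+\frac{(T/\kappa)^{2\theta}}T.
\]
Since $N(T/H)^{3/2}=T$, the expression \eqref{keyN} is $\preccurlyeq TH(1+H^{1+2\theta}/T)$. The hypothesis $N\le T^{19/26}$ says precisely that $H^{1+2\theta}\le T$, and $TH=(NT^2)^{2/3}$. \qed

\end{document}
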